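\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Pin}{Pin}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\newtheorem{proposition}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\title{Manifold covers of hyperbolic orbifolds with few cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every cusped hyperbolic $3$-orbifold, and every cusped arithmetic hyperbolic $n$-orbifold with $n\ge3$, has a finite manifold cover with at most two cusps above each cusp, and with exactly one cusp above each cusp whose point group has even order. The bound two is sharp. As a consequence, there are orientable $1$-cusped hyperbolic manifolds in all dimensions up to $11$. The proof combines the geometry of sparse configurations of walls and horoballs with group theoretic Dehn filling.

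\smallskip
\noindent\textbf{Keywords.} Hyperbolic orbifold, cusp, Selberg's lemma, horoball, virtually special group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Gamma\subset\Isom\HH^n$, $n\ge3$, be a non-cocompact lattice, and let $O=\HH^n/\Gamma$ be the associated cusped orbifold. The cusps of $O$ correspond to the $\Gamma$-orbits of parabolic fixed points $\xi\in\partial\HH^n$. The stabiliser $\Gamma_\xi$ is a crystallographic group with translation lattice $L_\xi\cong\ZZ^{n-1}$, and the finite group $\Gamma_\xi/L_\xi$ is called the \emph{point group} of the cusp. By Selberg's lemma, $O$ is finitely covered by a manifold. The usual proof passes to a congruence subgroup, and each cusp of $O$ then splits into many cusps. It is natural to ask how much of this splitting can be avoided.

The question is closely tied to the problem of Long and Reid \cite{LR1,LR2} whether there are $1$-cusped hyperbolic $n$-manifolds of finite volume for $n\ge4$. Kolpakov and Martelli \cite{KM} constructed such manifolds for $n=4$, and we know of no example in the literature for $n\ge5$. On the other hand, there are $1$-cusped arithmetic $n$-\emph{orbifolds} for $n\le9$ (see \cite{Hild}). Stover \cite{Stover} found examples for $n=10$ and $11$, and he proved that there are none for $n\ge30$. The refinements of Selberg's lemma due to McReynolds \cite{McR} and to McReynolds, Reid and Stover \cite{MRS} control the topology of the cusps of a manifold cover, but they give no upper bound for their number.

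In this work, we prove the following result.

\begin{theorem*}
Let $O$ be a cusped hyperbolic $n$-orbifold of finite volume, $n\ge3$, and suppose that $n=3$ or that $O$ is arithmetic. Then $O$ has infinitely many finite manifold covers $M$ such that
\begin{enumerate}
\item[(i)] at most two cusps of $M$ lie above each cusp of $O$;
\item[(ii)] exactly one cusp of $M$ lies above each cusp of $O$ whose point group has even order.
\end{enumerate}
\end{theorem*}

Orbifolds and manifolds are not assumed to be orientable. The number two in (i) cannot be lowered, and the parity condition in (ii) cannot be dropped.

\begin{propA}
There is a non-orientable $1$-cusped hyperbolic $3$-orbifold, with point group of order $3$, all of whose finite manifold covers, orientable or not, have an even number of cusps.
\end{propA}

Applied to the known $1$-cusped orbifolds, the Theorem answers the question of Long and Reid for $5\le n\le 11$.

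\begin{propB}
For each $n$ with $3\le n\le11$, there are infinitely many orientable arithmetic hyperbolic $n$-manifolds with exactly one cusp.
\end{propB}

We obtain $M$ by cutting a manifold cover along hypersurfaces which run into the cusps, and by regluing it so that the cusps merge. Several of the ingredients have precedents. For $n=3$, surfaces all of whose ends have one prescribed slope in one cusp were constructed by Cooper and Futer \cite{CF}, building on Masters and Zhang \cite{MZ} and on Baker and Cooper \cite{BC2}; see also Tidmore \cite{Tid}. We use their idea of passing to the boundary of a union of hypersurfaces and cusps, but we assemble the union in a different way, which works in all dimensions. The selection of disjoint walls in a cover where they have bounded size is reminiscent of Agol's colouring argument \cite{Agol}. The use of the malnormal special quotient theorem for matching hypersurfaces goes back to Wise \cite{Wise}.

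The paper is organised as follows. Section~\ref{sec:walls} collects the group theoretic results which we quote, introduces walls, and provides two lemmas about sparse families of walls. Section~\ref{sec:proof} contains the proof of the Theorem. We first construct walls all of whose ends have the same direction. Then we find a manifold cover with an isometric copy of such a wall in every cusp, and finally we merge the cusps three at a time. Propositions A and B are proved in Section~\ref{sec:final}, where we also indicate the cases which remain open.

\section{Walls in cusped hyperbolic orbifolds}\label{sec:walls}

\subsection{Cusps and covers}\label{sub:cusps}

Let $O=\HH^n/\Gamma$ be as in the Theorem. Fix a $\Gamma$-invariant family of disjoint closed horoballs $B_\xi$, one at each parabolic fixed point $\xi$. The \emph{depth} of a point of $B_\xi$ is its distance from $\partial B_\xi$, and all other points have depth $0$. Let $B_\xi(s)$ be the set of points of $B_\xi$ of depth at least $s$.

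By \cite[Proposition 3.1]{MRS}, there is a torsion-free, orientation-preserving normal subgroup $\Lambda_0\subset\Gamma$ of finite index in which the stabiliser of each $\xi$ is the translation group $P_\xi=\Lambda_0\cap L_\xi$. We fix $\Lambda_0$. A \emph{direction} at $\xi$ is a subgroup $A\subset L_\xi$ with $L_\xi/A\cong\ZZ$.

A finite manifold cover of $O$ is the same thing as a connected complete hyperbolic manifold of finite volume with an atlas whose transition maps belong to $\Gamma$. We will recognise covers in this way.

\subsection{Separability and Dehn filling}\label{sub:tools}

The group $\Lambda_0$ is hyperbolic relative to its cusp subgroups, and it is virtually compact special. For $n=3$, this is due to Wise \cite{Wise}; see also \cite[Theorem A]{GM}. For arithmetic groups, it follows from \cite{BHW,BW} together with \cite[Theorem 15.13]{Wise}. We use it through the following known results.

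\begin{enumerate}
\item[(T1)] A subgroup $H\subset\Lambda_0$ is geometrically finite if and only if it is relatively quasiconvex. Equivalently, the points of depth $0$ on the geodesic segments with endpoints in a given $H$-orbit lie at bounded distance from this orbit. The intersection of two such subgroups is geometrically finite \cite{Hruska}.

\item[(T2)] Geometrically finite subgroups of $\Lambda_0$ are separable \cite[Theorem 1.3]{CDW}, and so are products of two of them \cite[Corollary 1.4]{MM}. Quasiconvex subgroups of a hyperbolic virtually compact special group are separable \cite{HW}.

\item[(T3)] Let $G$ be virtually compact special and hyperbolic relative to $P_1,\dots,P_l$. There are finite index subgroups $\dot P_j\subset P_j$ with the following property. If $N_j\subset\dot P_j$ is normal in $P_j$, and $P_j/N_j$ is finite or virtually cyclic for all $j$, then $G/\langle\!\langle N_1,\dots,N_l\rangle\!\rangle$ is hyperbolic and virtually compact special \cite[Theorem 2]{Einstein}. The groups $P_j/N_j$ embed in this quotient, which is hyperbolic relative to them \cite[Theorem 1.1]{Osin}. In particular, they form an almost malnormal family of quasiconvex subgroups.

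\item[(T4)] Let $G$ be hyperbolic and virtually compact special, and let $Q_0,\dots,Q_l$ be quasiconvex subgroups such that conjugates of $Q_i$ and $Q_j$ have finite intersection for $i\ne j$. Then there are a normal subgroup $\dot G$ of finite index and homomorphisms $\rho_i\colon\dot G\to Q_i$ such that $\rho_i$ is the identity on $\dot G\cap Q_i$ and is trivial on $\dot G\cap gQ_jg^{-1}$ for all $g\in G$ and $j\neq i$ \cite[Theorem 1.6]{Shepherd}.

\item[(T5)] Let $H\subset\Lambda_0$ be geometrically finite, and put $D=H\cap P_\xi$. If $D\subset P'\subset P_\xi$ and all elements of $P'\setminus D$ are sufficiently long, then $\langle H,P'\rangle=H*_DP'$. This group is geometrically finite, and each of its parabolic subgroups is conjugate in it to a subgroup of $H$ or of $P'$ \cite[Theorem 1.1]{MP}.

\item[(T6)] Let $H\subset\Lambda_0$ be geometrically finite. Consider a filling of $\Lambda_0$ with kernels $N_\xi\subset P_\xi$ which is sufficiently long and $H$-wide. This means that, for finitely many $\xi$, the groups $N_\xi$ and $N_\xi(H\cap P_\xi)$ avoid certain finite subsets of $P_\xi\setminus\{1\}$ and of $P_\xi\setminus H$, respectively. Then the image $\bar H$ of $H$ is relatively quasiconvex, and the kernel of $H\to\bar H$ is generated by the groups $H\cap N_\xi$. Moreover, in the cusped space of the filling, each geodesic with endpoints in $\bar H$ lies at uniformly bounded distance from the image of a geodesic with endpoints in $H$ \cite[Corollary 4.3, Propositions 4.5 and 4.6]{GM}.
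\end{enumerate}

\subsection{Walls}\label{sub:walls}

A \emph{wall} is a properly embedded co-oriented hypersurface $V\subset\HH^n$, possibly disconnected, together with a geometrically finite subgroup $S\subset\Lambda_0$ which preserves $V$ and its co-orientation. We require that, for all large $s$,
\begin{itemize}
\item $S$ acts cocompactly on the set of points of $V$ of depth at most $s$;
\item each set $V\cap B_\xi(s)$ is empty or is the intersection of $B_\xi(s)$ with one hyperplane through $\xi$.
\end{itemize}
In the second case, $\xi$ is a \emph{foot} of $V$. There are finitely many $S$-orbits of feet. The translations in $L_\xi$ which preserve the hyperplane form a direction, the \emph{direction of $V$ at $\xi$}. For $g\in\Gamma$, the translate $gV$ is a wall with group $gSg^{-1}$. A wall is \emph{simple} if $V$ is connected and every parabolic fixed point of $S$ is a foot.

\begin{lem}\label{lem:simple}
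For every direction $A$ at a parabolic fixed point $\xi$, there is a simple wall with foot $\xi$ and direction $A$.
\end{lem}

\begin{proof}
If $\Gamma$ is arithmetic, then it is commensurable to the group of integral units of a rational quadratic form of signature $(n,1)$. The point $\xi$ is given by a rational isotropic vector $e$, and $A$ corresponds to a rational hyperplane in $e^\perp/e$. Let $v\in e^\perp$ be a rational normal vector of this hyperplane, and put $V=v^\perp\cap\HH^n$. The stabiliser in $\Lambda_0$ of $V$ and its co-orientation is a lattice in $\Isom V$, so that $V$ is a simple wall.

If $n=3$, then by \cite[Theorem 1.2]{CF} there is a quasi-Fuchsian surface group $S\subset\Lambda_0$ with a cusp at $\xi$ of slope $A$. We lift to $\HH^3$ an embedded core surface of $\HH^3/S$ which is totally geodesic in the cusps.
\end{proof}

If two walls meet deep inside a horoball, then they also meet at depth $s$. Hence, the intersecting pairs of $\Gamma$-translates of two given walls fall into finitely many $\Lambda_0$-orbits.

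\begin{lem}\label{lem:embed}
For every wall $V$ with group $S$, there is a finite index subgroup $\Lambda_V\subset\Lambda_0$ containing $S$ such that
\begin{enumerate}
\item[(i)] $\lambda V\cap V=\emptyset$ for all $\lambda\in\Lambda_V\setminus S$;
\item[(ii)] the $\Lambda_V$-translates of $V$ with a given foot $\xi$ all have the same direction and the same co-orientation at $\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
We take $\Lambda_V=SN$ for a suitable normal subgroup $N\subset\Lambda_0$ of finite index. The elements $g\in\Lambda_0\setminus S$ with $gV\cap V\ne\emptyset$ form finitely many double cosets $SgS$. By (T2), we can exclude them from $SN$, and this gives (i).

Next, consider representatives of the $S$-orbits of feet. If $\xi$ and $g\xi$, $g\in\Lambda_0$, are distinct representatives, then $g\notin SP_\xi$, and by (T2) we can arrange that $g\notin SNP_\xi$. Then any two feet of $V$ which are equivalent under $\Lambda_V$ are equivalent under $S$. Therefore, the $\Lambda_V$-translates of $V$ with foot $\xi$ form one orbit under the translation group $\Lambda_V\cap P_\xi$.
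\end{proof}

The intersection number with $V/S$ defines a homomorphism $\Lambda_V\to\ZZ$. It vanishes on $S$ by (i), and by (ii) it does not vanish on the stabiliser of any foot.

\subsection{The selection of walls}\label{sub:select}

The next lemma allows us to thin out a family of walls without losing any foot.

\begin{lem}\label{lem:select}
Let a group $G$ act on sets $\cW$ and $\Xi$. Let there be given an invariant incidence relation $I\subset\cW\times\Xi$ and an invariant symmetric relation, called conflict, between distinct elements of $\cW$, each consisting of finitely many orbits of pairs. Suppose that
\begin{enumerate}
\item[(a)] every element of $\Xi$ is incident with an element of $\cW$;
\item[(b)] the stabilisers $G_W$, $W\in\cW$, are separable;
\item[(c)] some homomorphism $\varphi\colon G\to\ZZ$ vanishes on every $G_W$ and on no $G_\xi$, $\xi\in\Xi$.
\end{enumerate}
Then $\cW$ has a subset without conflicts which is invariant under a finite index subgroup of $G$ and which still satisfies {\rm(a)}.
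\end{lem}

\begin{proof}
By (b), after passing to a normal subgroup of finite index, we may assume that no two elements of the same orbit are in conflict. Put $G_N=\varphi^{-1}(N\ZZ)$, and consider the finite graph with vertex set $I/G_N$ in which two distinct vertices are joined if they have representatives $(W,\xi)$ and $(W',\xi')$ such that $W$ and $W'$ are equal or in conflict. Since $G_N$ contains all the groups $G_W$, the degrees in this graph are bounded by a number $\Delta\ge1$ independent of $N$.

Partition the vertices according to the $G_N$-orbit of $\xi$. If $p\in G_\xi$ and $\varphi(p)\neq0$, then the pairs $(p^jW,\xi)$ represent at least $N/|\varphi(p)|$ different vertices. As $\Xi/G$ is finite, all parts have at least $2\Delta$ vertices when $N$ is large. By Haxell's theorem \cite{Haxell}, a graph of maximal degree at most $\Delta$ whose vertices are partitioned into parts of size at least $2\Delta$ has an independent set meeting every part. The elements of $\cW$ which occur in such an independent set form the required subset.
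\end{proof}

\subsection{Clusters of walls and horoballs}\label{sub:clusters}

Consider finitely many simple walls and their $\Gamma$-translates. For such a wall $W$, let $Y_W$ be a closed metric neighbourhood of the convex hull of its limit set, with a fixed radius so large that $W\subset Y_W$. By geometric finiteness, the group of $W$ acts cocompactly on each part of $Y_W$ of bounded depth. After shrinking the horoballs, we may assume that $Y_W$ meets $B_\xi$ only if $\xi$ is a foot of $W$. A family of these walls is \emph{$R$-separated} if, for distinct members $W$ and $W'$, no two points of $Y_W$ and $Y_{W'}$ of depth at most $R$ lie within distance $R$ of one another.

Let $\Lambda\subset\Lambda_0$ be of finite index, and let $\cF_1,\dots,\cF_m$ be $\Lambda$-invariant families of these walls. Let $\Xi$ be a $\Lambda$-invariant set of parabolic fixed points such that each point outside $\Xi$ is a foot in at most one of the families. Fix $\rho>0$, and put $r=2m$. The \emph{pieces} are the sets $Y_W$, indexed by the members $W$ of the families, and the horoballs $B_\xi(2\rho)$ with $\xi\in\Xi$. Call a point of $\HH^n$ \emph{hidden} if it lies in some $B_\eta(2\rho)$ with $\eta\notin\Xi$. Two pieces are \emph{linked} if they contain points at distance at most $r$, neither of which is hidden. A \emph{cluster} is a class of the equivalence relation generated by linking.

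\begin{lem}\label{lem:cluster}
There is a number $\rho=\rho(m)$ such that the following holds whenever all $\cF_j$ are $4\rho$-separated.
\begin{enumerate}
\item[(i)] The stabiliser in $\Lambda$ of a cluster is geometrically finite.
\item[(ii)] A cluster contains at most one wall with a given foot $\eta\notin\Xi$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cG$ be the graph whose vertices are the pairs $(Y,x)$, where $Y$ is a piece and $x\in Y$. Join $(Y,x)$ and $(Y',x')$ if $d(x,x')\le r$, and if either $Y=Y'$ or neither point is hidden. The components of $\cG$ correspond to the clusters. We claim that there is a number $a=a(m)$ with the following property: if $u=(Y,x)$ and $u'=(Y',x')$ are joined by a path in $\cG$ whose points lie in a closed ball $Q\subset\HH^n$ of radius $\rho$, then
\begin{equation}\label{eq:local}
d_{\cG}(u,u')\le a\,d(x,x')+a\,.
\end{equation}

Suppose first that $Q\subset B_\xi(2\rho)$. If $\xi\in\Xi$, we can join $u$ to $u'$ along a geodesic in the piece $B_\xi(2\rho)$. If $\xi\notin\Xi$, the given path stays in one piece, and this piece is convex. In both cases \eqref{eq:local} follows.

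Otherwise, all points of $Q$ have depth at most $4\rho$. Then $Q$ meets at most one piece from each family and at most one horoball piece. If $Q$ contains a hidden point, then $Q\subset B_\eta$ for some $\eta\notin\Xi$. It then meets only one piece, and we are done. So assume that $Q$ contains no hidden point.

Consider the chains in $Q$ from $u$ to $u'$ which consist of geodesic segments $\sigma_1,\dots,\sigma_q$, each lying in a piece, with jumps of length at most $r$ between consecutive segments. Choose one which minimises $\sum|\sigma_i|+(r+1)q$. By convexity, it uses no piece twice, so that $q\le m+1$. By minimality, no interior point of $\sigma_i$ lies within distance $r$ of another segment. The segments, the jumps and $[x,x']$ form a polygon with $2q$ sides. Since triangles in $\HH^n$ are $1$-slim, each point of $\sigma_i$ lies within $2q-2\le r$ of another side. Hence, it lies within $2r$ of a corner or within $r$ of $[x,x']$. This gives $|\sigma_i|\le d(x,x')+2r+8qr$, and \eqref{eq:local} follows.

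By \eqref{eq:local}, geodesics of $\cG$ project to $(\rho/r)$-local quasigeodesics in $\HH^n$, with constants depending only on $m$. For $\rho$ large in terms of $m$, they are therefore uniform global quasigeodesics \cite[Chapitre 3]{CDP}. Thus each component of $\cG$ is quasi-isometrically embedded in $\HH^n$, and the union of the pieces of a cluster is quasiconvex. The stabiliser of the cluster acts cocompactly on each part of this union of bounded depth. Now (T1) gives (i).

Finally, let $W\ne W'$ have the foot $\eta\notin\Xi$. Choose points $x_k\in Y_W$ and $x_k'\in Y_{W'}$ on rays towards $\eta$, with depth tending to infinity and $d(x_k,x_k')\to0$. A path in $\cG$ between the corresponding vertices has to leave $B_\eta(2\rho)$, so that its length tends to infinity. Hence, these vertices lie in different components.
\end{proof}

\section{Proof of the Theorem}\label{sec:proof}

\subsection{Walls with a single direction}\label{step1}

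\begin{proposition}\label{prop:wall}
Let $A$ be a direction at $\xi_0$. Then there is a wall $V$ with foot $\xi_0$ such that every parabolic element of its group $S$ is conjugate in $\Lambda_0$ to an element of $A$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:simple}, we can choose at one point of each $\Gamma$-orbit of parabolic fixed points $n-1$ simple walls whose directions at this point have trivial intersection. We take $\xi_0$ as one of these points and $A$ as one of the directions. For each chosen wall $W$, consider the family of its $\Lambda_W$-translates. These families have finitely many $\Gamma$-translates $\cF_1,\dots,\cF_m$. We number them so that $\cF_1$ has the foot $\xi_0$ with direction $A$. Let $\Lambda$ be a normal subgroup of finite index in $\Gamma$ which lies in all the groups $\Lambda_W$, and let $\rho=\rho(m)$.

\smallskip
\emph{Step 1. Thinning out.} Apply Lemma~\ref{lem:select} to the action of $\Lambda$ on $\cF_j$ and on the set of its feet. Two walls are in conflict if they violate $4\rho$-separation, and $\varphi$ is the intersection number introduced after Lemma~\ref{lem:embed}. We obtain $4\rho$-separated subfamilies $\cF_j'\subset\cF_j$ with the same feet as $\cF_j$, all invariant under a finite index subgroup $\Lambda'\subset\Lambda$.

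\smallskip
\emph{Step 2. Clearing the point $\xi_0$.} Fix $j\ge2$, and apply Lemma~\ref{lem:cluster} to the group $\Lambda'$, the set $\Xi=\Lambda\xi_0$ and the family $\cF_j'$, the other families being taken empty. Let $Z$ be the cluster of $B_{\xi_0}(2\rho)$, and let $H$ be its stabiliser. The cluster $Z$ contains all walls of $\cF_j'$ with foot $\xi_0$.

There are finitely many $H$-orbits of pairs $(W,\eta)$, where $W$ is a wall in $Z$ and $\eta\notin\Xi$ is a foot of $W$. For a representative of each orbit, choose $p\in\Lambda'\cap P_\eta$ with $pW\ne W$. By Lemma~\ref{lem:cluster}(ii), we have $p\notin H$. By Lemma~\ref{lem:cluster}(i) and (T2), there is a finite index subgroup $\Lambda_j'\subset\Lambda'$ which contains $H$ but none of these elements $p$. Then $pW$ lies in no $\Lambda'_j$-translate of $Z$, since $pW\in\lambda Z$ implies $\lambda^{-1}p\in H$.

Remove from $\cF_j'$ all walls in the $\Lambda_j'$-translates of $Z$. The remaining family $\cF_j''$ does not have $\xi_0$ as a foot, but it has all the feet of $\cF_j$ outside $\Lambda\xi_0$.

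\smallskip
\emph{Step 3. The wall.} Put $\cF_1''=\cF_1'$ and $\Lambda''=\bigcap_{j\ge2}\Lambda'_j$. Apply Lemma~\ref{lem:cluster} to the group $\Lambda''$ and all the families $\cF_j''$, where now $\Xi$ is the complement of $\Lambda''\xi_0$. Let $W_0\in\cF_1''$ have the foot $\xi_0$, let $Z$ be its cluster, and let $H$ be the stabiliser of $Z$.

Take a thin $\Lambda''$-invariant neighbourhood $N$, with smooth boundary, of the union of all the walls of the families $\cF''_j$ and all the horoball pieces. We choose $N$ such that, deep inside the horoballs at $\Lambda''\xi_0$, it is a union of disjoint slabs, one around each wall. Each component of $N$ belongs to one cluster. Let $V_0$ be the component of $\partial N$ which contains a chosen side of the slab around $W_0$ at $\xi_0$. Let $U_j$ be the component of $\HH^n\setminus\bigcup\cF_j''$ containing $V_0$, and let $H_j\subset\Lambda''$ be its stabiliser. Define $V$ to be the union of those components of $\partial N$ which belong to $Z$ and lie in $U_1\cap\dots\cap U_m$, co-oriented out of $N$, and put
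\[
S=H\cap H_1\cap\dots\cap H_m\,.
\]

A geodesic with endpoints in $U_j$ which leaves $U_j$ through a wall $W$ must return through $W$, and it lies in $Y_W$ in between. The group $H_j$ acts cocompactly on the points of depth $0$ in the union of $\overline{U}_j$ and these sets $Y_W$. By (T1), the groups $H_j$, and hence also $S$, are geometrically finite.

If $\lambda\in\Lambda''$ and $\lambda V$ meets $V$, then $\lambda\in S$. Thus $V/S$ is a union of components of $\partial N/\Lambda''$, which is compact outside the cusps. At a point $\eta\in\Lambda''\xi_0$, the cluster $Z$ has at most one wall, and at most one side of the slab around this wall lies in $U_1$. At the other parabolic fixed points, $V$ has bounded depth. Hence, $V$ is a wall with foot $\xi_0$.

Let $p\in S$ be parabolic with fixed point $\eta$, and suppose that $\eta$ is a foot of $W\in\cF_j''$. Then $p$ lies in the direction of $W$ at $\eta$. Indeed, otherwise the walls $p^kW$ are disjoint and nested, and $U_j$ lies between two consecutive ones, in contradiction to $pU_j=U_j$. If $\eta\notin\Lambda\xi_0$, this applies to $n-1$ directions with trivial intersection, which is impossible. Therefore, $\eta=\lambda\xi_0$ with $\lambda\in\Lambda$, and the family $\cF_1''$ shows that $p\in\lambda A\lambda^{-1}$.
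\end{proof}

\subsection{A disjoint family of walls}\label{step2}

Let $C_1,\dots,C_k$ be the cusps of $O$, with representative points $\xi_1,\dots,\xi_k$. Call $C_i$ \emph{even} if its point group has even order. In this case, choose $\sigma_i\in\Gamma_{\xi_i}$ whose linear part has order $2$, and a surjection $L_{\xi_i}\to\ZZ$ whose sign is reversed by $\sigma_i$. Let $A_i$ be its kernel. If $C_i$ is not even, let $A_i$ be any direction at $\xi_i$. Let $V_i$, with group $S_i$, be a wall given by Proposition~\ref{prop:wall} for $A_i$. Fix a normal subgroup $\Lambda_1\subset\Gamma$ of finite index which lies in all the groups $\Lambda_{V_i}$.

For each $\Lambda_0$-orbit in $\Gamma\xi_i$, choose one element $g\in\Gamma$ such that $g\xi_i$ lies in this orbit. For $x\in\Lambda_0g$, put $A_{x\xi_i}=xA_ix^{-1}$. This assigns a direction $A_\xi$ to every parabolic fixed point in a $\Lambda_0$-equivariant way. Let $\cW$ be the set of walls $xV_i$, indexed by the cosets $xS_i$, where $x\in\Lambda_0g$ or, if $C_i$ is even, $x\in\Lambda_0g\sigma_i$, for one of the chosen elements $g$. It consists of finitely many $\Lambda_0$-orbits.

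Call a subgroup $H\subset\Lambda_0$ \emph{adapted} if it is geometrically finite and $H\cap P_\xi\subset A_\xi$ for all $\xi$. Since $\Lambda_0$ is normal and $\sigma_i$ normalises $A_i$, the groups of all the walls in $\cW$ are adapted.

These groups have infinite covolume, so that each of them moves some half-space off itself by all its non-trivial elements. We can choose representatives of the $\Lambda_0$-orbits in $\cW$ such that the complements of these half-spaces have disjoint closures in $\HH^n\cup\partial\HH^n$. By the Klein combination theorem (see also \cite{BC1}), the groups of the representatives generate a geometrically finite free product $Q$ whose parabolic elements are conjugate into the factors. Hence, $Q$ is adapted, and it contains a conjugate of the group of every wall in $\cW$.

For a sufficiently divisible integer $\mu$, let $K\subset\Lambda_1$ be the subgroup generated by all the groups $\mu A_\xi$, and put $G=\Lambda_0/K$. By (T3), the group $G$ is hyperbolic and virtually compact special. Its \emph{cusp subgroups} $\bar P_\xi=P_\xi/\mu A_\xi$ are abelian of rank one.

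\begin{lem}\label{lem:fill}
Let $H$ be adapted, and let $\mu$ be sufficiently divisible. Then $H\cap K$ is generated by the groups $H\cap\mu L_\xi$. The image $\bar H\subset G$ is quasiconvex and has finite intersection with every cusp subgroup.
\end{lem}

\begin{proof}
The filling is long and $H$-wide when $\mu$ is sufficiently divisible, and $H\cap\mu A_\xi=H\cap\mu L_\xi$. Thus (T6) gives the first assertion and the relative quasiconvexity of $\bar H$.

Suppose that $\bar H$ meets a cusp subgroup in an infinite group. Then geodesics with endpoints in $\bar H$ go arbitrarily deep into the corresponding horoball. By the last part of (T6) and the relative quasiconvexity of $H$, the cusp subgroup is of the form $\bar P_\xi$ with $D=H\cap P_\xi$ infinite. There are finitely many $H$-orbits of such points $\xi$. For a representative of each orbit, choose by (T5), independently of $\mu$, an element $t\in P_\xi\setminus A_\xi$ such that
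\[
H^+=\langle H,t\rangle=H*_D(D\times\langle t\rangle)\,.
\]
Let $\mu$ be so divisible that (T6) also applies to $H^+$. Then $H^+\cap K$ is generated by conjugates of subgroups of $H$. The homomorphism $H^+\to\langle t\rangle$ which kills $H$ and fixes $t$ therefore descends to the image of $H^+$ in $G$. So no non-trivial power of $t$ has its image in $\bar H$. This is a contradiction, since $t$ generates a finite index subgroup of $\bar P_\xi$.

Finally, a relatively quasiconvex subgroup with finite parabolic intersections is undistorted \cite{Hruska}, and hence quasiconvex.
\end{proof}

Fix $\mu$ such that Lemma~\ref{lem:fill} holds for $Q$ and for the groups of all the walls in $\cW$. Let $K_i\subset S_i$ be generated by the groups $S_i\cap\mu L_\xi$. As the family of lattices $\mu L_\xi$ is $\Gamma$-invariant, we have
\begin{equation}\label{eq:kernel}
K\cap xS_ix^{-1}=xK_ix^{-1}\qquad\text{for all }xV_i\in\cW\,.
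\end{equation}
The elements of $\cW/K$ give embedded hypersurfaces in $\HH^n/K$, which we still call walls. A \emph{marking} of a wall in $\cW$ is the choice of an element $x$ of its coset, and $x\xi_i$ is then its \emph{marked foot}.

\begin{proposition}\label{prop:family}
There are a torsion-free subgroup $G_1\subset\Lambda_1/K$ of finite index and a $G_1$-invariant subset $\cV\subset\cW/K$ with the following properties.
\begin{enumerate}
\item[(i)] Distinct walls in $\cV$ are disjoint, and their stabilisers in $G_1$ intersect trivially.
\item[(ii)] Every parabolic fixed point is the marked foot of a lift of a wall in $\cV$, for a suitable marking. If the point lies above an even cusp, both co-orientations occur at this point.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply (T4) to $\bar Q$ and to representatives of the cusp subgroups. Compose the homomorphisms to the cusp subgroups with the projections of these groups to $\ZZ$, and take all conjugates under $G$. This gives finitely many homomorphisms $\dot G\to\ZZ$. All of them vanish on the stabilisers of all walls, and on each group $\dot G\cap\bar P_\xi$ one of them does not vanish. A generic linear combination $\varphi$ therefore vanishes on none of the groups $\dot G\cap\bar P_\xi$.

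Let $\Xi$ be the set of pairs $(\xi,o)$ such that some marked wall in $\cW$ has the marked foot $\xi$ and the co-orientation $o$ at $\xi$. Declare this wall to be incident with the pair. Every parabolic fixed point occurs in $\Xi$, and above an even cusp it occurs with both co-orientations, by the choice of $\sigma_i$.

Two distinct walls in $\cW/K$ are in conflict if they meet or if their stabilisers in $G$ have infinite intersection. There are finitely many orbits of such pairs. For the first kind, this was noted in Section~\ref{sub:walls}. For the second kind, it holds because the corresponding cosets of quasiconvex subgroups come within a bounded distance of one another (see \cite{GMRS}). Now apply Lemma~\ref{lem:select} to the action of $\dot G$ on $\cW/K$ and $\Xi/K$, and pass to a torsion-free subgroup of finite index inside $\Lambda_1/K$.
\end{proof}

\subsection{Isometric walls in all cusps}\label{step3}

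By Lemma~\ref{lem:fill} and Proposition~\ref{prop:family}, representatives of the stabilisers in $G_1$ of the walls in $\cV$ and of the cusps of $\HH^n/K$ form a malnormal family of quasiconvex subgroups. The group $G_1$ is hyperbolic relative to this family \cite[Theorem 7.11]{Bow}, and we apply (T3) a second time.

For the cusp stabilisers, which are infinite cyclic, we take the trivial kernel. For the walls, we choose normal subgroups $T_i\subset S_i$ of finite index containing $K_i$, and we take the image of $xT_ix^{-1}$ as the kernel for the wall $xV_i$. By \eqref{eq:kernel}, the groups $T_i$ can be chosen so small that these kernels lie in the finite index subgroups prescribed by (T3) for all of the finitely many representatives.

We obtain a hyperbolic virtually compact special quotient $G^*$ of $G_1$. It acts by deck transformations on the manifold $X^*=\HH^n/K^*$, where $K^*\subset\Lambda_1$ is the preimage of the kernel of $G_1\to G^*$. The manifold $X^*$ has the following properties.
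\begin{itemize}
\item The walls in $\cV$ project to disjoint hypersurfaces with finite stabilisers. Each of them is a \emph{copy} of one of the hypersurfaces
\[
F_i=V_i/T_i\subset\HH^n/T_i\,,
\]
that is, the image of an embedding of $F_i$ induced by an element of $\Gamma$. The hypersurface $F_i$ has finitely many ends, and the point $\xi_i$ defines its \emph{marked end}.
\item Each cusp of $X^*$ has the cross-section $T^{n-2}\times\RR$, in which the ends of the walls appear as tori $T^{n-2}\times\{t\}$. The stabiliser of a cusp is infinite cyclic, and the stabilisers of distinct cusps intersect trivially.
\end{itemize}

Only finitely many walls have ends in each of two given distinct cusps of $X^*$. Indeed, there are finitely many $G^*$-orbits of triples consisting of a wall and two cusps containing ends of it, while the stabiliser of an ordered pair of distinct cusps is trivial. On the other hand, each cusp contains ends of infinitely many walls.

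\begin{proposition}\label{prop:cover}
There are a finite manifold cover $X$ of $O$ with torus cusps and a properly embedded co-oriented hypersurface $\Sigma\subset X$, with dual class $\psi\in H^1(X;\ZZ)$, such that the following holds. All the ends mentioned are totally geodesic with the directions $A_\xi$.
\begin{enumerate}
\item[(a)] Each cusp $c$ of $X$ contains a finite number $N_c\ge1$ of ends of $\Sigma$, all with the same co-orientation.
\item[(b)] For each $i$, a union of components of $\Sigma$ is a copy $F_i^0$ of $F_i$. In each cusp, the ends of $F_i^0$ are consecutive among those of $\Sigma$. If $F_i$ has $b$ ends and the marked end of $F_i^0$ lies in $c_0$, then
\[
N_{c_0}\ge2b\qquad\text{and}\qquad N_c\ge N_{c_0}+2b
\]
for every other cusp $c$ containing an end of $F_i^0$.
\item[(c)] Each cusp of $X$ above $C_i$ contains the marked end of a copy of $F_i$ on which $\psi$ vanishes. If $C_i$ is even, both co-orientations occur in this way.
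\end{enumerate}
\end{proposition}

\begin{proof}
For each $i$, choose a wall $F_i^0\subset X^*$ which is a copy of $F_i$. Let $\cL$ be the finite set of cusps which contain ends of these walls. The ends of $F_i^0$ lie above $C_i$, so that each $c\in\cL$ belongs to only one index $i$. By Lemma~\ref{lem:embed}, the ends of $F_i^0$ in $c$ have the same co-orientation, which we use to orient the factor $\RR$. Let $I_c\subset\RR$ be the smallest closed interval containing their positions. Call a wall \emph{forbidden} if it has an end in some $I_c$. There are finitely many forbidden walls, and the $F_i^0$ are among them.

For each cusp $c$ which contains an end of a forbidden wall, choose a wall $W_c$ with an end in $c$ which is not forbidden. For $c\in\cL$, we choose it without ends in the other cusps of $\cL$. By (T2), there is a torsion-free normal subgroup $G_2\subset G^*$ of finite index such that the forbidden walls, the walls $W_c$, and all the cusps containing their ends remain distinct in $X=X^*/G_2$. Since $G_2$ is torsion-free, the walls project to disjoint copies of the $F_i$ in $X$. Call such a copy \emph{allowed} if it is not the image of a forbidden wall.

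The dual class of a wall vanishes on the directions $A_\xi$. Its restriction to a cusp $c$ of $X$ is therefore given by one integer, the signed number of its ends in $c$. By Lemma~\ref{lem:embed}, this integer is non-zero whenever the wall has an end in $c$.

Consider the rational span of the classes of the allowed walls. Every cusp contains an end of an allowed wall, so that evaluation on any cusp is a non-zero functional on this span. Because of the walls $W_c$, the evaluations on the cusps in $\cL$ are linearly independent. Hence, there is an integral combination $\psi'$ of allowed walls which is non-zero on every cusp, positive on $\cL$, and satisfies $\psi'(c_0)<\psi'(c)$ for all pairs of cusps as in (b). Replace $\psi'$ by a large multiple, and represent it by a disjoint union $\Sigma'$ of parallel copies of allowed walls with suitable co-orientations.

If two ends of $\Sigma'$ in a cusp are adjacent among the ends of $\Sigma'\cup\bigcup F_i^0$ and have opposite co-orientations, we truncate both and join them by a tube $T^{n-2}\times[0,1]$. We repeat this at increasing depth as long as possible. The dual class is unchanged, and $\Sigma'$ stays disjoint from the $F_i^0$. For $c\in\cL$, all ends of $\Sigma'$ lie in the arc complementary to the image of $I_c$. Thus the process leaves $|\psi'(c)|$ equally co-oriented ends in every cusp $c$.

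The hypersurface $\Sigma=\Sigma'\cup\bigcup F_i^0$ satisfies (a) and (b). Its dual class is a combination of the classes of disjoint two-sided walls, and so it vanishes on every wall. Now (c) follows from Proposition~\ref{prop:family}(ii).
\end{proof}

\subsection{A block which permutes three ends}\label{step4}

Let $E$ be the set of ends of $\Sigma$. For $e\in E$, let $\pi(e)$ be the next end in the same cusp, in the sense of the co-orientation. By (a), cutting $X$ along $\Sigma$ decomposes all the cusps into slabs, one leading from the positive side of $e$ to the negative side of $\pi(e)$ for each $e\in E$.

Fix $i$. A \emph{layer} is the disjoint union of three copies of $X$ cut along $\Sigma$. Its boundary consists of two copies of $\Sigma\times\{1,2,3\}$, the \emph{entrance}, formed by the positive sides, and the \emph{exit}. A \emph{block} is obtained by stacking finitely many layers, exit to entrance, where at each exit we may permute the three copies of $F_i^0$. The deep part of a block consists of slabs, each leading from an end of its entrance to an end of its exit. In particular, a block contains no complete cusp, and it defines a permutation of $E\times\{1,2,3\}$.

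\begin{lem}\label{lem:block}
There is a block whose permutation is a $3$-cycle on the three copies of the marked end of $F_i^0$ and fixes all other ends.
\end{lem}

\begin{proof}
The permutations defined by blocks are closed under composition, and so they form a group. Let $E_i\subset E$ be the set of ends of $F_i^0$. The group contains $\pi\times\mathrm{id}$, which we also denote by $\pi$. It also contains the permutations $\alpha$ and $\beta$ which act on $E_i\times\{1,2,3\}$ by $(1\,2)$ and by $(2\,3)$, respectively, and fix all other ends.

Suppose that $c_0$ contains $a$ ends of $F_i^0$, and put $j=N_{c_0}+a-1$. On the ends in $c_0$, the permutation $\pi^j$ is the cyclic shift by $a-1$. As $N_{c_0}\ge2a$, the sets $E_i$ and $\pi^j(E_i)$ have exactly one common element $e$ in $c_0$. In any other cusp $c$ met by $F^0_i$, they are disjoint, since $b\le j\le N_c-b$ by (b).

Consequently, the commutator of $\alpha$ and $\pi^j\beta\pi^{-j}$ is a $3$-cycle on $\{e\}\times\{1,2,3\}$. Conjugation by a power of $\pi$ moves $e$ to the marked end.
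\end{proof}

Suppose that a finite manifold cover of $O$ contains three copies of $F_i$ and three copies of $\Sigma\setminus F_i^0$, all pairwise disjoint. Together they form a copy of $\Sigma\times\{1,2,3\}$. We cut along them and insert the block of Lemma~\ref{lem:block}, gluing the negative sides to the entrance and the positive sides to the exit.

All gluing maps are locally given by elements of $\Gamma$, and so they preserve the depth. The points of bounded depth form a compact set, and the slabs fit together to form complete cusps. Hence, the result is a finite union of finite manifold covers of $O$.

To describe its cusps, we regard each cusp as a circle of slabs. Cutting at an end $x$ produces two boundary points $x^-$ and $x^+$. If $x,y,z$ are the marked ends of the three copies of $F_i$, suitably ordered, then the insertion joins
\begin{equation}\label{eq:move}
x^-\text{ to }y^+,\qquad y^-\text{ to }z^+,\qquad z^-\text{ to }x^+,
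\end{equation}
and it restores the old connection at every other end. We call this a \emph{move} at $x,y,z$.

\subsection{Merging the cusps}\label{step5}

We use two kinds of moves.

(1) If $x,y,z$ lie on three distinct circles, then \eqref{eq:move} joins these into one circle. On the circle of $x$, the effect is merely to insert an arc at $x$.

(2) Suppose that $x$ and $y$ lie on one circle with opposite co-orientations, and that $z$ lies on a second circle. After cutting, we have three arcs, from $x^+$ to $y^+$, from $x^-$ to $y^-$, and from $z^+$ to $z^-$. By \eqref{eq:move}, they are joined in this order into one circle.

Let $c_1,\dots,c_l$ be the cusps of $X$ above $C_i$. By Proposition~\ref{prop:cover}(c), each of them contains the marked end of a copy of $F_i$. We plan moves of the first kind for the triples
\[
(c_1,c_2,c_3),\quad(c_1,c_4,c_5),\quad\dots
\]
They leave one cusp if $l$ is odd, and two cusps if $l$ is even. If both $l$ and $C_i$ are even, we add a move of the second kind, using two oppositely co-oriented marked ends in $c_1$ and one marked end in $c_l$. The previous moves only insert arcs into the circle of $c_1$, so that these two co-orientations remain opposite. Hence, a single cusp is left.

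It remains to make the hypersurfaces needed for all these moves, for all $i$, pairwise disjoint. Let $q$ be a prime larger than all the numbers $N_c$, and let $X_q\to X$ be the cyclic cover of degree $q$ defined by $\psi$. By (a), exactly one cusp of $X_q$ lies above each cusp of $X$. The class $\psi$ vanishes on $\Sigma$ and on the copies of $F_i$ which we use, so that each of these hypersurfaces has $q$ disjoint lifts to $X_q$, permuted by the deck group. A lift of one of them meets only a bounded number of the lifts of another, with a bound independent of $q$. For $q$ large, we can therefore choose, one after the other, pairwise disjoint lifts for all the moves.

Perform all the moves on $X_q$. The resulting manifold has at most two cusps above each $C_i$, and only one if $C_i$ is even. Each of its components covers $O$, and so it has at least one cusp above each $C_i$. Hence, there are at most two components, and each of them satisfies (i) and (ii). One of them has at least $q/2$ times the volume of $X$. Letting $q$ tend to infinity, we obtain infinitely many covers. This completes the proof of the Theorem. \qed

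\section{Final remarks}\label{sec:final}

We first show that the Theorem is sharp.

\begin{proof}[Proof of Proposition A]
Every edge cut of a pentagonal prism which does not cut off a single vertex has at least four edges. By Rivin's theorem \cite{Rivin}, the prism has a unique realisation as an ideal polyhedron in $\HH^3$ with all dihedral angles equal to $\pi/3$. Let $R$ be its reflection group. Its rotation group
\[
D=\langle a,h\mid a^5,\ h^2,\ (ha)^2\rangle
\]
acts simply transitively on the ten vertices. Thus the lattice $R\rtimes D$ has one cusp, whose stabiliser is the reflection group of an equilateral triangle. Let $\chi\colon R\rtimes D\to\{\pm1\}$ be the character which equals $-1$ on the face reflections and on $h$, and put $\Gamma=\ker\chi$. Then $\HH^3/\Gamma$ is non-orientable and has one cusp, with point group of order $3$.

Consider the Clifford algebra of $\RR^{3,1}$ with $v^2=-\langle v,v\rangle$. The spacelike unit vectors generate a double cover $\Pin$ of $\Isom\HH^3$, in which the stabiliser of a point is $\Pin^-(3)$. We define a homomorphism from $R\rtimes D$ to the subgroup $\langle i\rangle\Pin$ of the complexified algebra. The reflection in a face with outward unit normal $v$ is sent to $iv$, which has order $2$. For adjacent faces, we have $\langle v,w\rangle=-\frac12$. So $u=(iv)(iw)$ satisfies $u+u^{-1}=-1$, and hence $u^3=1$.

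Let $\tilde a$ be the lift of $a$ of order $5$, and let $\tilde h$ be a lift of $h$. Then $\tilde h^2=(\tilde h\tilde a)^2=-1$, and we send $a$ to $\tilde a$ and $h$ to $i\tilde h$. Conjugation by these elements permutes the outward normals in the same way as $a$ and $h$. Thus all relations hold. By the definition of $\chi$, the homomorphism restricts to a lift $\Gamma\to\Pin$.

This lift induces a $\Pin^-$ structure on every finite manifold cover $M$ of $\HH^3/\Gamma$. The cusps of $M$ are tori. A translation in $L_\xi$ lifts to a unipotent element times a sign, and the sign is a character $L_\xi\to\{\pm1\}$. It is invariant under a rotation of order $3$ and is therefore trivial. Hence, each cusp torus of $M$ carries the structure defined by a translation-invariant framing. Such a torus represents the class $4$ in the bordism group $\Omega_2^{\Pin^-}\cong\ZZ/8$ (see \cite{KT}). Since the union of the cusp tori bounds, their number is even.
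\end{proof}

In order to apply the Theorem to the $1$-cusped orbifolds mentioned in Section~\ref{sec:intro}, we need orientable examples with an even cusp. We recall a uniform description of such examples.

\begin{proof}[Proof of Proposition B]
For $n=3,\dots,11$, let $L_0$ be the root lattice
\[
A_2,\quad A_3,\quad D_4,\quad D_5,\quad E_6,\quad E_7,\quad E_8,\quad E_8\oplus A_1,\quad E_8\oplus A_2\,,
\]
respectively. Each of these lattices is unique in its genus. Indeed, a lattice in the genus is the orthogonal complement of a primitive copy of $E_6$, $D_5$, $D_4$, $A_3$, $A_2$, $A_1$, $0$, $E_7$, $E_6$, respectively, in an even unimodular lattice of rank $8$ or $16$. The latter must be $E_8$ or $E_8\oplus E_8$, and the copy is unique up to automorphisms.

Put $L=U\oplus L_0$, where $U$ is the even unimodular lattice of signature $(1,1)$. The discriminant form of $L$ has no non-zero isotropic element. Therefore, every primitive isotropic vector $e\in L$ satisfies $\langle e,L\rangle=\ZZ$, and it lies in a summand isomorphic to $U$. The complement of this summand lies in the genus of $L_0$, and so it is isomorphic to $L_0$. Thus the automorphisms of $L$ which preserve $\HH^n$ act transitively on the rational isotropic lines.

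The stabiliser of such a line contains a reflection, so that the orientation-preserving subgroup $\Gamma$ is still transitive. The orientable arithmetic orbifold $\HH^n/\Gamma$ has one cusp, with point group $\mathrm{SO}(L_0)$. This group contains $-1$ if $n=3$, and the product of the reflections in two orthogonal roots if $n\ge4$. Hence, its order is even, and the Theorem applies.
\end{proof}

The proof of the Theorem uses the assumptions on $O$ only through virtual compact specialness and Lemma~\ref{lem:simple}. It therefore applies to every non-cocompact lattice with these two properties. It gives no explicit bound for the degree of $M$, and it does not prescribe the flat cross-sections of the cusps.

For a cusp whose point group has odd order, the Theorem does not decide whether one cusp or two are needed above it. In particular, the orbifold in Proposition A is non-orientable, and we do not know whether every orientable $1$-cusped hyperbolic $3$-orbifold with point group of order $1$ or $3$ has a $1$-cusped manifold cover.

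\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture} (with an appendix by I.~Agol, D.~Groves and J.~Manning), Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{BC1} M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in $3$-manifolds}, J. Topol. \textbf{1} (2008), 603--642.

\bibitem{BC2} M.~Baker and D.~Cooper, \emph{Finite-volume hyperbolic $3$-manifolds contain immersed quasi-Fuchsian surfaces}, Algebr. Geom. Topol. \textbf{15} (2015), 1199--1228.

\bibitem{BHW} N.~Bergeron, F.~Haglund and D.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. (2) \textbf{83} (2011), 431--448.

\bibitem{BW} N.~Bergeron and D.~Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. \textbf{134} (2012), 843--859.

\bibitem{Bow} B.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012), 1250016.

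\bibitem{CDW} E.~Chesebro, J.~DeBlois and H.~Wilton, \emph{Some virtually special hyperbolic $3$-manifold groups}, Comment. Math. Helv. \textbf{87} (2012), 727--787.

\bibitem{CF} D.~Cooper and D.~Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic $3$-manifolds}, Geom. Topol. \textbf{23} (2019), 241--298.

\bibitem{CDP} M.~Coornaert, T.~Delzant and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math., vol.~1441, Springer, Berlin, 1990.

\bibitem{Einstein} E.~Einstein, \emph{Hierarchies for relatively hyperbolic virtually special groups}, arXiv:1903.12284.

\bibitem{GMRS} R.~Gitik, M.~Mitra, E.~Rips and M.~Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. \textbf{350} (1998), 321--329.

\bibitem{GM} D.~Groves and J.~Manning, \emph{Quasiconvexity and Dehn filling}, Amer. J. Math. \textbf{143} (2021), 95--124.

\bibitem{HW} F.~Haglund and D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

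\bibitem{Haxell} P.~Haxell, \emph{A note on vertex list colouring}, Combin. Probab. Comput. \textbf{10} (2001), 345--347.

\bibitem{Hild} T.~Hild, \emph{The cusped hyperbolic orbifolds of minimal volume in dimensions less than ten}, J. Algebra \textbf{313} (2007), 208--222.

\bibitem{Hruska} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010), 1807--1856.

\bibitem{KT} R.~Kirby and L.~Taylor, \emph{Pin structures on low-dimensional manifolds}, Geometry of low-dimensional manifolds~2, London Math. Soc. Lecture Note Ser., vol.~151, Cambridge Univ. Press, 1990, pp.~177--242.

\bibitem{KM} A.~Kolpakov and B.~Martelli, \emph{Hyperbolic four-manifolds with one cusp}, Geom. Funct. Anal. \textbf{23} (2013), 1903--1933.

\bibitem{LR1} D.~Long and A.~Reid, \emph{On the geometric boundaries of hyperbolic $4$-manifolds}, Geom. Topol. \textbf{4} (2000), 171--178.

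\bibitem{LR2} D.~Long and A.~Reid, \emph{All flat manifolds are cusps of hyperbolic orbifolds}, Algebr. Geom. Topol. \textbf{2} (2002), 285--296.

\bibitem{MP} E.~Mart\'inez-Pedroza, \emph{Combination of quasiconvex subgroups of relatively hyperbolic groups}, Groups Geom. Dyn. \textbf{3} (2009), 317--342.

\bibitem{MZ} J.~Masters and X.~Zhang, \emph{Closed quasi-Fuchsian surfaces in hyperbolic knot complements}, Geom. Topol. \textbf{12} (2008), 2095--2171.

\bibitem{McR} D.~B.~McReynolds, \emph{Controlling manifold covers of orbifolds}, Math. Res. Lett. \textbf{16} (2009), 651--662.

\bibitem{MRS} D.~B.~McReynolds, A.~Reid and M.~Stover, \emph{Collisions at infinity in hyperbolic manifolds}, Math. Proc. Cambridge Philos. Soc. \textbf{155} (2013), 459--463.

\bibitem{MM} A.~Minasyan and L.~Mineh, \emph{Quasiconvexity of virtual joins and separability of products in relatively hyperbolic groups}, arXiv:2207.03362.

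\bibitem{Osin} D.~Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. \textbf{167} (2007), 295--326.

\bibitem{Rivin} I.~Rivin, \emph{A characterization of ideal polyhedra in hyperbolic $3$-space}, Ann. of Math. (2) \textbf{143} (1996), 51--70.

\bibitem{Shepherd} S.~Shepherd, \emph{Imitator homomorphisms for special cube complexes}, arXiv:2107.10925.

\bibitem{Stover} M.~Stover, \emph{On the number of ends of rank one locally symmetric spaces}, Geom. Topol. \textbf{17} (2013), 905--924.

\bibitem{Tid} J.~Tidmore, \emph{Cocompact cubulations of mixed $3$-manifolds}, Groups Geom. Dyn. \textbf{12} (2018), 1429--1460.

\bibitem{Wise} D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies, vol.~209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
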